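\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep,topsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\net}{\operatorname{net}}
\let\le\leqslant
\let\ge\geqslant
\let\epsilon\varepsilon

\begin{document}

\title[Near-optimal distance labels]{Near-optimal distance labels:\\ Planar posets and acyclic planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{06A07, 05C10, 05C78}
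\keywords{Poset, planar digraph, labeling scheme, reachability, approximate distance}

\begin{abstract}
In 2004, Thorup gave labels of $\Oh(\log^2 n)$ bits for reachability in planar digraphs, and labels of $\Oh(\log^2 n\log(nN))$ bits for $(1+\epsilon)$-approximate distances when edge lengths are integers up to $N$. Blake, Micek and Trotter asked whether a factor $\log n$ can be removed from the first bound. We replace this factor by a power of $\log\log n$ in the second, more general bound, for all acyclic planar digraphs. We also prove a nearly matching lower bound, valid for every constant stretch. In particular, for posets with planar cover graphs, approximating the length of a shortest saturated chain between two elements requires labels of $\log^2 n$ bits, and this many suffice, up to powers of $\log\log n$. In undirected unweighted planar graphs, $\Oh(\log n)$ bits are known to be enough.
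\end{abstract}

\maketitle

\section{Introduction}

\subsection{Boolean dimension and reachability labels}

Graphs and posets in this paper are finite, and logarithms are binary. A poset has \emph{Boolean dimension} at most $d$ if there are $d$ linear orders on its elements such that the outcomes of comparing $x$ with $y$ in these orders determine whether $x\le y$. Ne\v{s}et\v{r}il and Pudl\'ak~\cite{NP89} asked whether this parameter is bounded for planar posets. Behind the question is a problem about encodings. In an $n$-element poset of bounded Boolean dimension, each element has a label of $\Oh(\log n)$ bits, namely its positions in the orders, and any two elements can be compared from their labels alone.

Blake, Micek and Trotter~\cite{BMT22} bounded the Boolean dimension of posets with a planar cover graph and a unique minimal element. This gives reachability labels of $\Oh(\log n)$ bits for planar digraphs in which some vertex reaches all others. They posed the general case as follows.

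\begin{problem}[\cite{BMT22}]\label{prob:reach}
Can reachability in $n$-vertex planar digraphs be decided from labels of $\Oh(\log n)$ bits?
\end{problem}

Thorup's scheme~\cite{Tho04} uses $\Oh(\log^2 n)$ bits. It separates the digraph recursively along directed paths, and a vertex stores a position on each of $\Oh(\log n)$ paths. Holm, Rotenberg and Thorup~\cite{HRT15} saved the logarithmic factor for centralized data structures, where a query may consult shared tables.

\subsection{Approximate distances}

When $x<y$ in a poset, one may also ask how far apart $x$ and $y$ are, that is, for the length of a shortest saturated chain from $x$ to $y$. More generally, let the edges of a digraph have nonnegative lengths. We write $d(u,v)$ for the least length of a directed path from $u$ to $v$, with $d(u,v)=\infty$ if there is none. Reachability is the case in which all lengths are zero.

For planar digraphs with lengths in $\{0,\dots,N\}$ and fixed $\epsilon>0$, Thorup~\cite{Tho04} approximates distances within a factor $1+\epsilon$ from labels of $\Oh(\log^2n\log(nN))$ bits. There are $\Oh(\log(nN))$ distance scales, and each costs as much as his reachability scheme. Le and Wulff-Nilsen~\cite{LW21} improved the corresponding centralized structure by more than a logarithmic factor. For undirected unweighted planar graphs, the tree covers of Chang, Conroy, Le, Milenkovi\'c, Solomon and Than~\cite{CCLMST23} give labels of $\Oh(\log n)$ bits. We know of no earlier improvement of the label length in the directed case, even for acyclic digraphs. Our first main theorem is the following.

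\begin{theorem}\label{thm:upper}
There is an absolute constant $c$ such that, for every $\epsilon\in(0,1]$, acyclic planar digraphs with at most $n$ vertices and lengths in $\{0,\dots,N\}$ admit a distance labeling scheme of stretch $1+\epsilon$ with labels of
\[
\Oh\bigl(\log n\cdot\log(nN)\cdot(\epsilon^{-1}+\log\log n)^{c}\bigr)\ \text{bits.}
\]
\end{theorem}

The second shows that both remaining logarithms are needed.

\begin{theorem}\label{thm:lower}
Fix $\alpha\ge1$. Let $n$ and $N$ be sufficiently large, with $\log N\le n^{1/4}$. Every distance labeling scheme of stretch $\alpha$ for acyclic planar digraphs with at most $n$ vertices and lengths in $\{0,\dots,N\}$ uses labels of
\[
\Omega\bigl(\log n\cdot\log N/\log\log N\bigr)\ \text{bits.}
\]
For posets with at most $n$ elements, a planar cover graph, a zero and a one, where every cover relation has length $1$, labels of $\Omega(\log^2n/\log\log n)$ bits are needed.
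\end{theorem}

Thus, for every fixed stretch greater than $1$, the optimal label length for posets with planar cover graphs is $\log^2n$ up to powers of $\log\log n$. The same holds for acyclic planar digraphs with polynomially bounded lengths.

The proof of Theorem~\ref{thm:upper} also answers Problem~\ref{prob:reach} up to a power of $\log\log n$; see Corollary~\ref{cor:reach}. It does not remove that power, and it does not bound Boolean dimension. It also uses acyclicity throughout, so we leave open whether Theorem~\ref{thm:upper} holds for planar digraphs with directed cycles. We make no claim about decoding time.

Here is the main idea. A directed path can cross another from left to right or from right to left. We construct a recursive decomposition whose separators keep turning right onto suitable shortest paths. In this decomposition, all left-to-right crossings can be encoded in about $\log n$ bits per vertex in total. A mirror-image decomposition handles right-to-left crossings. A shortest path that escapes both encodings crosses two separators in opposite directions, and planarity forces all such paths through a few bottlenecks.

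Section~\ref{sec:scale} reduces Theorem~\ref{thm:upper} to one distance scale, and Section~\ref{sec:prelim} collects notation and basic tools. The decomposition is built in Section~\ref{sec:twice}. Section~\ref{sec:upper} combines it with its mirror image. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, which can be read independently.

\section{Distance labeling schemes and a single scale}\label{sec:scale}

A \emph{labeling scheme} for a class of digraphs consists of a decoding function and, for each digraph in the class, an assignment of binary strings to its vertices. The decoder may depend on the parameters $n,N,\epsilon$, but not on the digraph. From the labels of $u$ and $v$, it returns a value $\delta(u,v)\in[0,\infty]$. The scheme has \emph{stretch $\alpha$} if $d(u,v)\le\delta(u,v)\le\alpha\, d(u,v)$ for all $u,v$. We assume $n\ge4$ and $N\ge1$.

\begin{theorem}\label{thm:scale}
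There is an absolute constant $c$ such that, for every $\epsilon\in(0,1]$, acyclic planar digraphs with at most $n$ vertices and nonnegative real lengths admit a labeling scheme with labels of $\Oh(\log n\cdot(\epsilon^{-1}+\log\log n)^c)$ bits, for which
\begin{enumerate}
\item $\delta(u,v)\ge d(u,v)$ for all $u,v$; and
\item $\delta(u,v)\le d(u,v)+\epsilon$ whenever $d(u,v)\le1$.
\end{enumerate}
\end{theorem}

To deduce Theorem~\ref{thm:upper}, let $\Delta$ range over the numbers $2^j$ with $0\le j\le\lceil\log(nN)\rceil$. Apply Theorem~\ref{thm:scale}, with error $\epsilon/2$, to the lengths divided by $\Delta$, and concatenate the labels. The decoder multiplies each answer by its $\Delta$, takes the minimum, and rounds down. Distances are integers, so the result is at least $d(u,v)$, and it is $0$ when $d(u,v)=0$. If $1\le d(u,v)<\infty$, the scale with $d(u,v)\le\Delta<2d(u,v)$ has error at most $\epsilon\, d(u,v)$.

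Contracting the strong components of a planar digraph gives an acyclic planar digraph. Setting all lengths to zero, we obtain:

\begin{corollary}\label{cor:reach}
Reachability in $n$-vertex planar digraphs can be decided from labels of $\Oh(\log n\cdot(\log\log n)^c)$ bits.
\end{corollary}

\section{Notation, Terminology and Basic Tools}\label{sec:prelim}

Until the end of Section~\ref{sec:upper}, we are proving Theorem~\ref{thm:scale}. Set
\[
\eta=\epsilon/14,\qquad \kappa=\eta^{-1}+\log\log n.
\]
A quantity is \emph{small} if it is $\Oh(\kappa^{c'})$ for an absolute constant $c'$. A label is \emph{compact} if its length is a small multiple of $\log n$.

For a directed path $P$, we write $|P|$ for its length and $xPy$ for its subpath from $x$ to $y$. We say that $x\le y$ on $P$ if $x$ equals or precedes $y$. The vertices of a path other than its ends are \emph{inner}.

Increase the edge lengths by tiny generic amounts, so that shortest paths are unique in every subgraph and no path grows by more than $\eta$. A \emph{geodesic} is a shortest directed path. A directed path is \emph{short} if its length is at most $2$.

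\subsection{The setup}
We first apply Thorup's layering~\cite{Tho04}. In each weak component, choose a vertex $r_0$ and set $L_0=\{r_0\}$. For odd $i$, let $L_i$ consist of the unassigned vertices reachable from earlier layers by a short path. For even $i>0$, use short paths to earlier layers instead. Every vertex lies in a layer of index at most $2n$.

If $L_i$ is the first layer met by a short path, then that path lies in the subgraph $G_i$ induced by $L_i\cup L_{i+1}\cup L_{i+2}$. Each vertex lies in at most three of these subgraphs, and can name them with $\Oh(\log n)$ bits. So it suffices to label each $G_i$ and take the least of the answers.

Fix $G=G_i$, with at least two vertices. The layers before $L_i$ induce a connected graph, which we contract to a vertex $r$. If $i=0$, let $r$ be a new neighbor of $r_0$. Extend the resulting simple undirected graph to a triangulation $T$ of the sphere. Distances always refer to $G$; the vertex $r$ and the other edges of $T$ are used only for cutting.

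For $j\ge1$, every vertex of $L_j$ is joined to an earlier layer by a short path that lies in $L_j$ except for one end. Hence every vertex of $T$ has a \emph{root walk}: a walk to $r$ made of at most three short geodesics of $G$, each traversed in either direction, and at most one further edge.

For each vertex $x$ of $G$, draw two new vertices $x^+,x^-$ inside a face of $T$ incident with $x$. Add to $G$, but not to $T$, edges $x^+x$ and $xx^-$ of length zero. We call $x^+$ a \emph{source}, $x^-$ a \emph{sink}, and both \emph{terminals}. It remains to give the terminals compact labels with the following property. For a source $u$ and a sink $v$, the labels yield an upper bound on $d(u,v)$, whose error is at most $13\eta$ when $d(u,v)\le2$.

\subsection{Crossings}
Since $G$ is acyclic, two geodesics visit their common vertices in the same order. Since shortest paths are unique, \emph{the intersection of two geodesics is empty or a path.}

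Let $W$ and $P$ be geodesics. We say that $W$ \emph{crosses} $P$ if $W\cap P$ is nonempty, contains no end of $W$ or $P$, and the edges of $W$ just before and just after it lie on different sides of $P$. The crossing is \emph{positive} if $W$ passes from the right of $P$ to its left, and \emph{negative} otherwise.

\begin{proposition}\label{pro:cross}
Let $W$ and $P$ be geodesics.
\begin{enumerate}
\item $W$ crosses $P$ positively if and only if $P$ crosses $W$ negatively.
\item Suppose that $W$ meets a subpath $P'$ of $P$ and avoids the ends of $P'$. Then $W$ crosses $P'$ if and only if it crosses $P$, and the signs agree.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i), contract $W\cap P$ to a vertex and inspect the cyclic order of the four edges there. In (ii), $W\cap P$ is connected, so it equals $W\cap P'$.
\end{proof}

\subsection{Serving vertices and portals}
A vertex $z$ \emph{serves} a directed path $P$ from $x$ to $y$ if $d(x,z)+d(z,y)\le|P|+2\eta$. A vertex that serves a subpath of $P$ serves $P$.

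A source $u$ \emph{records} $z$ by storing $d(u,z)$ rounded up to a multiple of $\eta$, or $\infty$ if $d(u,z)>3$. A sink $v$ records $z$ by storing $d(z,v)$ in the same way. This takes a small number of bits, since $z$ is identified only by its position in a list. If $u$ and $v$ record the same list, and a vertex on it serves a short geodesic from $u$ to $v$, then their labels give $d(u,v)$ with error at most $4\eta$.

Let $A$ be a geodesic. For $0\le i\le\lceil3/\eta\rceil$, the $i$th \emph{out-portal} of a vertex $x$ on $A$ is the first vertex $a$ of $A$ with $d(x,a)\le i\eta$, if there is one. If $y\in A$ and $d(x,y)\le3$, then for some $i$ with $i\eta\le d(x,y)+\eta$, the $i$th out-portal satisfies $a\le y$ on $A$. \emph{In-portals} are defined by reversing all edges.

\subsection{Discs}
Let $X$ be a face of a connected plane graph formed by at least one edge of $T\cup G$. Cutting the sphere along the boundary $\partial X$ gives a closed disc $D(X)$, in which a vertex or edge of $\partial X$ may have several copies. The edges of $G$ form a digraph in this disc, and its directed walks project to directed walks of $G$.

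Consider any digraph drawn in a closed disc $D$, with distances $d_D$, and a short path $Q$ on the boundary. For $z\le y$ on $Q$ and a vertex $x$ that reaches $y$, set
\[
\loss_x(z,y)=d_D(x,z)+|zQy|-d_D(x,y).
\]

\begin{proposition}\label{pro:disc}
Let $s$ be a boundary vertex of $D$.
\begin{enumerate}
\item There is a set $\net(s,Q)$ of $\Oh(1/\eta)$ vertices of $Q$ such that, for each $y\in Q$ with $d_D(s,y)\le4$, some $z\in\net(s,Q)$ has $z\le y$ and $\loss_s(z,y)\le\eta$.
\item Suppose that $s,x,z,y$ occur in this cyclic order on the boundary, with coincidences allowed, and that $s$ and $x$ reach $y$. Then $\loss_x(z,y)\le\loss_s(z,y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $t$ be the last vertex of $Q$. The function $\varphi(y)=d_D(s,y)+|yQt|$ is nonincreasing along $Q$, and $\loss_s(z,y)=\varphi(z)-\varphi(y)$. For (i), take the first vertex with $\varphi\le i\eta$, for each $i\le\lceil6/\eta\rceil$.

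In (ii), we may assume that $s$ reaches $z$. Shortest paths from $s$ to $z$ and from $x$ to $y$ must meet. Exchanging their suffixes gives $d_D(x,z)+d_D(s,y)\le d_D(s,z)+d_D(x,y)$.
\end{proof}

\section{The Part of the Proof That Is Used Twice}\label{sec:twice}

\subsection{Bridges}
Let $P$ and $Q$ be short geodesics. A \emph{bridge} from $P$ to $Q$ is a short geodesic with at least one edge such that:
\begin{enumerate}
\item it meets $P$ only in its first vertex, which is an inner vertex of $P$;
\item it meets $Q$ only in its last vertex, which is an inner vertex of $Q$; and
\item its first edge is on the left of $P$ and its last edge is on the left of $Q$, or both are on the right.
\end{enumerate}

\begin{lemma}\label{lem:bridge}
There is a set $Z(P,Q)$ of $\Oh(1/\eta)$ vertices, containing the ends of $P$, $Q$ and $P\cap Q$, such that every bridge from $P$ to $Q$ or from $Q$ to $P$ is served by a vertex of $Z(P,Q)$. The same holds for every short geodesic that crosses $P$ and $Q$ with opposite signs.
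\end{lemma}
\begin{proof}
By symmetry, we consider only bridges from $P$ to $Q$ that use the left sides. Suppose that $S$ is a tree which is the union of $P$, $Q$ and at most one more geodesic. Let $D$ be the disc obtained by cutting along $S$. The inner vertices of $P$ that have degree $2$ in $S$ and are not on $Q$ form $\Oh(1)$ subpaths. Their left copies are directed boundary paths with $D$ on their left. The same is true for $Q$.

For each such pair of copies $P',Q'$, take $\net(s,Q')$, where $s$ is the first vertex of $P'$. Both copies run the same way around $D$. So $s,x,z,y$ are in cyclic order whenever $x\in P'$ and $z\le y$ on $Q'$. By Proposition~\ref{pro:disc}, these nets serve every bridge that lifts to $D$ and whose ends have degree $2$ in $S$.

If $P$ and $Q$ meet, take $S=P\cup Q$. Then all bridges under consideration are served.

If $P$ and $Q$ are disjoint, fix one such bridge $R$, if there is any, and take $S=P\cup R\cup Q$. Add the ends of $R$ and the sets $Z(P,R)$ and $Z(R,Q)$ from the previous case. Let $W$ be a bridge avoiding the ends of $R$. If $W$ does not cross $R$, it lifts to $D$. If it crosses $R$ positively, it ends with a bridge from $R$ to $Q$. If it crosses $R$ negatively, it begins with a bridge from $P$ to $R$. In each case $W$ is served.

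Finally, let a short geodesic $W$ cross $P$ and $Q$ with opposite signs. If $W$ meets $P\cap Q$, then it contains an end of $P\cap Q$, since otherwise the signs would agree by Proposition~\ref{pro:cross}(ii). If not, the part of $W$ between the two crossings is a bridge.
\end{proof}

\subsection{Regions and Frames}
An \emph{arc} is a path in $T$ that is a single edge or a geodesic of length at most $\eta$. It is \emph{proper} if it has an inner vertex. Only proper arcs can be crossed. A \emph{frame} is a connected subgraph of $T$ with some vertices designated as \emph{corners}, such that all other vertices have degree $2$ and the corners divide it into arcs.

A \emph{hierarchy} is a rooted tree of open discs, called \emph{regions}. The root is the complement of one edge of $T$ at $r$. Each region $X$ has a frame $F(X)$, obtained from $\partial X$ by keeping its corners, adding further corners, and adding \emph{new arcs} inside $X$. The \emph{children} of $X$ are the faces of $F(X)$ inside $X$, and their boundaries inherit arcs and corners from $F(X)$. If $X$ is a face of $T$, then it is a leaf, and its frame is the triangle with three corners. The \emph{size} of $X$ is the number of arcs around $D(X)$. Three facts follow from the definitions.
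\begin{enumerate}[label=\textup{(H\arabic*)}]
\item Every proper arc of $F(X)$ is a subpath of a new arc of $X$ or of an ancestor of $X$.
\item Distinct new arcs of $X$ and its ancestors share no inner vertex.
\item If a geodesic has an end at a terminal in $X$, avoids the corners of $\partial X$ and crosses no arc of $\partial X$, then it lifts to $D(X)$.
\end{enumerate}

We need a version of the usual cycle separator argument in which the paths need not form a tree.

\begin{proposition}\label{pro:split}
Let $X$ be a region, with a probability distribution on the faces of $T$ in $X$. For each vertex $x$ of $T$ in $X\cup\partial X$, let $P_x$ be a walk in $T$ from $x$ that stops on first reaching $\partial X$. Then there is a face $f=xyz$ in $X$ such that every component of $X\setminus(\partial f\cup P_x\cup P_y\cup P_z)$ other than $f$ has probability at most $1/2$.
\end{proposition}
\begin{proof}
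Suppose that every $f$ has a component $\Omega_f\ne f$ of probability greater than $1/2$. Let $e=xy$ be an edge inside $X$. The walk $P_x\cup e\cup P_y$ can be closed along $\partial X$. So there is a $\mathbb Z_2$-valued function $\chi_e$ on the faces in $X$ that changes exactly across the edges inside $X$ which this walk uses an odd number of times. Normalize $\chi_e$ to vanish on the component of $X\setminus(P_x\cup e\cup P_y)$ of probability greater than $1/2$. That component contains $\Omega_f$ for both faces $f$ at $e$. For $e\subseteq\partial X$, set $\chi_e=0$.

For a face $f=xyz$, the function $\chi_{xy}+\chi_{yz}+\chi_{zx}+1_f$ changes across no edge inside $X$, and it vanishes on $\Omega_f$. Hence it is zero. Summing over all $f$ cancels every $\chi_e$ and gives $\sum_f1_f=0$, which is false.
\end{proof}

\subsection{Teeth}
A geodesic is \emph{clean for $X$} if it contains no corner, and crosses no arc, of the frames of $X$ and its ancestors.

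Let $A$ be a proper new arc of $X$, and let $u$ be a source in $X$. Consider the short geodesics from $u$ that are clean for $X$, meet $A$ only in their last vertex, and arrive there from the left of $A$. For each $i\le\lceil2/\eta\rceil$, among those of length at most $i\eta$ choose the one ending earliest on $A$, if there is any. The chosen paths are the \emph{teeth of $u$ on $A$}. The teeth of a sink are defined dually: they start on $A$, leave it to the right, and are chosen to start as late as possible.

Such a tooth is \emph{alive} at a proper descendant $Y$ of $X$ if $Y$ contains its terminal and it is clean for the parent of $Y$. It \emph{dies} at the lowest region where it is alive. It is not clean for that region. This is also true at a leaf, since there the neighbor of its terminal is a corner.

\begin{proposition}\label{pro:alive}
A tooth alive at $Y$ has its nonterminal end on $\partial Y$. If $Y$ has size $b$, then each terminal has $\Oh(b/\eta)$ teeth alive at $Y$.
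\end{proposition}
\begin{proof}
By (H3), the tooth lies in $Y\cup\partial Y$. Its nonterminal end is an inner vertex of a new arc of a proper ancestor, so it is not in $Y$. By (H1) and (H2), each arc of $\partial Y$ contains inner vertices of at most three such new arcs.
\end{proof}

\subsection{Choosing the Frames}
We now build a hierarchy from the root down. At each region $X$, each terminal $u\in X$ has a weight $w_X(u)\ge1$, and $w(X)$ denotes the sum of these weights. At the root, all weights are $1$.

Let $\pi_X$ be the probability distribution on the teeth alive at $X$ in which a tooth has probability proportional to the weight of its terminal. For such a tooth $\tau$, set
\[
\lambda(\tau)=\pi_X(\tau)+\pi_X\{\tau':\tau\text{ crosses }\tau'\text{ positively}\}.
\]
Proposition~\ref{pro:cross}(i) gives the inequality on which the construction rests:
\begin{equation}\label{eq:key}
\pi_X\{\tau':\tau'\text{ crosses }\tau\text{ negatively}\}\le\lambda(\tau).
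\end{equation}

Suppose that $X$ is not a leaf. For a vertex $x$ of $T$ in $X\cup\partial X$, define a walk $P_x$ in stages, stopping as soon as it reaches $\partial X$. In stage $0$, set $\lambda_0=1/2$ and follow the root walk of $x$. Stage $i$ ends at the first vertex lying on an alive tooth $\tau$ with $\lambda(\tau)\le\lambda_i^2$. We then \emph{switch}: set $\lambda_{i+1}=\lambda(\tau)$, and in stage $i+1$ follow $\tau$ towards its nonterminal end. The values $\lambda_i$ decrease, so by Proposition~\ref{pro:alive} the walk does reach $\partial X$.

Apply Proposition~\ref{pro:split} to these walks. At even depths, use the uniform distribution on faces. At odd depths, choose one edge of each arc around $D(X)$, and give each chosen edge an equal share of probability, placed on its adjacent face. Set
\[
F(X)=\partial X\cup\partial f\cup P_x\cup P_y\cup P_z.
\]
The three walks consist of \emph{pieces}, each a short geodesic or a single edge. The added corners are $x,y,z$, the ends of the pieces, the ends of the pairwise intersections of pieces, and $\Oh(1/\eta)$ vertices on each piece that divide it into arcs.

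An alive tooth is \emph{costly} at $X$ if it avoids the corners of $F(X)$ and crosses a new arc of $X$ negatively. For a terminal $u\in X$, let $g_X(u)$ be the maximum of $\lambda(\tau)^{-1/2}$ over its costly teeth, or $1$ if it has none. The weight of $u$ in its child region is $w_X(u)g_X(u)$. This completes the construction.

\begin{lemma}\label{lem:hierarchy}
The hierarchy has depth $\Oh(\log n)$, and every frame has a small number of arcs. There is a small $K$ such that each terminal has at most $K$ teeth alive at any region. Moreover, $\log w(X)=\Oh(\log n\log\kappa)$ for every region $X$.
\end{lemma}
\begin{proof}
The number of faces in a nonleaf region is at least halved every two levels, which bounds the depth. Let $q=\lceil c_0\kappa\rceil$ for a large absolute constant $c_0$. We prove by induction on depth that every walk has at most $q$ switches. Within the induction, implied constants do not depend on $c_0$.

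If this holds at $X$, then $X$ has at most $a=\Oh(q^2/\eta)$ new arcs. At most three corners are added on $\partial X$, and they cause at most six subdivisions around $D(X)$. So if $X$ has size $b$, its children have size at most $b+2a+6$. At odd depths they have size at most $b/2+2a+6$. Thus all sizes stay at most $4(2a+6)$. By Proposition~\ref{pro:alive}, we may take $K=\Oh(q^4)$.

A costly tooth $\tau$ negatively crosses an arc lying in some stage $i$ of one of the three walks. It contains a vertex of that stage other than the last, so $\lambda(\tau)>\lambda_i^2$. If $i\ge1$, then $\tau$ also negatively crosses the tooth followed in that stage. By~\eqref{eq:key}, the teeth doing so have total probability at most $\lambda_i$. Hence each stage $i\ge1$ contributes at most $1$ to the sum below, and stage $0$ contributes at most $2$:
\[
\sum_{\tau\text{ costly}}\pi_X(\tau)\lambda(\tau)^{-1/2}\le3(q+2).
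\]
The normalizing denominator of $\pi_X$ is at most $Kw(X)$. So each child has total weight at most $(1+3K(q+2))\,w(X)$.

Now suppose that the bound on switches holds at all proper ancestors of a region $Y$. Then $\log(Kw(Y))=\Oh(\log n\log q)$. After $i\ge1$ switches in $Y$,
\[
\frac1{Kw(Y)}\le\lambda_i\le2^{-2^i}.
\]
Therefore $i\le\log\log n+\log\log q+\Oh(1)\le q$ when $c_0$ is large. This completes the induction, and the stated bounds follow.
\end{proof}

\subsection{Marks}
The next lemma replaces the end of each tooth by a vertex that is nearly as useful and is cheap to describe.

\begin{lemma}\label{lem:marks}
For each proper new arc $A$, there are nonnegative functions $p_A^+,p_A^-$ on its vertices, each with sum at most $1$, and for each tooth $\tau$ on $A$ there is a vertex $m(\tau)\in A$, such that:
\begin{enumerate}
\item if $\tau$ goes from a source $u$ to $y$, then $m(\tau)\le y$ on $A$ and $d(u,m(\tau))\le|\tau|+3\eta$;
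\item if $\tau$ goes from $y$ to a sink $v$, then $y\le m(\tau)$ on $A$ and $d(m(\tau),v)\le|\tau|+3\eta$; and
\item for each source, the sum of $\log(1/p_A^+(m(\tau)))$ over all its teeth, on all arcs $A$, is at most a small multiple of $\log n$. The same holds for sinks with $p_A^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ be a new arc of $X$. Let $M$ be twice the largest number of children of a region, so $M$ is small. We define $p_A^+$ as the distribution of the output of the following experiment, which may fail to give an output.

First choose a proper descendant $Y$ of $X$, giving probability $M^{-j}$ to each descendant $j$ levels below $X$. Then choose a vertex $z$ in one of three equally likely ways:
\begin{enumerate}[label=\textup{(\alph*)}]
\item take a uniform corner of $F(Y)$;
\item take a uniform proper arc $S$ of $F(Y)$, and a uniform $z\in Z(S,A)$;
\item take a tooth $\tau'$ according to $\pi_Y$, and a uniform $z\in Z(\tau',A)$.
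\end{enumerate}
Finally, output a uniform out-portal of $z$ on $A$. For $p_A^-$, use in-portals.

Let $\tau$ be a tooth on $A$ that dies at $Y$, which is $j$ levels below $X$. If $z$ serves $\tau$, then some portal of $z$ satisfies (i) or (ii). So we estimate the probability that $z$ serves $\tau$, given that $Y$ was chosen.

Whenever $\tau$ crosses a short geodesic $S$ positively, it contains a bridge between $S$ and $A$. Indeed, a tooth of a source leaves $S$ to the left and then reaches $A$ from the left. A tooth of a sink leaves $A$ to the right and then reaches $S$ from the right.

If $\tau$ contains a corner of $F(Y)$, or crosses one of its arcs positively, then (a) or (b) succeeds with probability at least the reciprocal of a small number. Otherwise $\tau$ crosses an arc of $F(Y)$ negatively. This arc is new, as $\tau$ is alive at $Y$, so $\tau$ is costly. In (c), with probability $\lambda(\tau)$, either $\tau'=\tau$ or $\tau$ crosses $\tau'$ positively. In both cases, $Z(\tau',A)$ contains a vertex serving $\tau$.

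Thus the output satisfies (i) or (ii) with probability at least $M^{-j}g_Y^{-2}/M'$, where $M'$ is small and $g_Y$ is evaluated at the terminal of $\tau$.

This probability may be spread over many vertices, so we modify the functions once more. Consider a source tooth from $u$ to $y$, and let $\rho$ be this lower bound. Let $I$ be the subpath of $A$ that ends at $y$ and starts at the first successful output, meaning the first output obtained above from a serving vertex $z$. Then $p_A^+(I)\ge\rho$. Lay out the masses $p_A^+$ consecutively in $[0,1]$, in the order of $A$. The vertices of $I$ cover an interval of length at least $\rho$. Its interior contains a dyadic rational whose reduced denominator $2^\ell$ is at most $2/\rho$.

Give each dyadic rational in $(0,1)$ with reduced denominator $2^\ell$ the mass $4^{-\ell}$. These masses sum to less than $1$. Transfer each to a vertex whose interval contains it, if there is one, and let $p_A^+$ now denote the resulting function. Some vertex $m(\tau)\in I$ has new mass at least $\rho^2/4$.

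To check (i) for this vertex, note that the serving vertices used above lose at most $\eta$ rather than $2\eta$. Indeed, each lies on $\tau$ or comes from a net in the proof of Lemma~\ref{lem:bridge}. We count only such vertices as successful. Passing to a portal loses at most $\eta$, and moving forward along $A$ to $m(\tau)$ loses at most $\eta$. Sinks are treated symmetrically.

We now have
\[
\log\bigl(1/p_A^\pm(m(\tau))\bigr)=\Oh(j\log\kappa+\log g_Y).
\]
Sum this over the teeth of one terminal. Since $j$ counts the regions where a tooth is alive, the values $j$ sum to $\Oh(K\log n)$. At most $K$ teeth die at each region. The sum of $\log g_Y$ over the regions containing the terminal is the logarithm of its final weight. Statement (iii) follows from Lemma~\ref{lem:hierarchy}.
\end{proof}

\subsection{Negative Crossings}

\begin{lemma}\label{lem:oneside}
The terminals have compact labels that yield an upper bound $\delta(u,v)$ on $d(u,v)$ for each source $u$ and sink $v$, with the following property. Let $W$ be a short geodesic from $u$ to $v$, and let $X$ be the lowest region containing both. Then either $\delta(u,v)\le|W|+13\eta$, or all of the following hold: $X$ is not a leaf, $W$ avoids the corners of $F(X)$, and every crossing of $W$ with an arc of $F(X)$ is positive.
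\end{lemma}
\begin{proof}
Number the children and the arcs of each region. A terminal stores the sequence of children leading to its leaf, so the decoder can identify the regions common to $u$ and $v$. For each region $Y$ containing it, the terminal records the corners of $F(Y)$ and the sets $Z(A,A')$ for all proper arcs $A,A'$ of $F(Y)$.

Next, fix proper new arcs $A,A'$ of $Y$, possibly equal, and an integer $0\le i\le\lceil2/\eta\rceil$. For $x\in A$ and $y\in A'$, write $x\to y$ if $d(x',y')\le i\eta$ for some $x'\ge x$ on $A$ and $y'\le y$ on $A'$. This implies $d(x,y)\le(i+2)\eta$. The set of all $y$ with $x\to y$ is a suffix of $A'$, which shrinks as $x$ advances. So disjoint copies of $A$ and $A'$ can be merged into one linear order in which $x$ precedes $y$ exactly when $x\to y$.

Weight this order by $p_A^+/2$ and $p_{A'}^-/2$. We use the alphabetic codes of Gilbert and Moore~\cite{GM59}: given positive weights $p_1,\dots,p_t$ with sum at most $1$, there are binary words in increasing lexicographic order, none a prefix of another, the $j$th of length at most $\log(1/p_j)+2$. For each $(A,A',i)$, a source stores the words of the marks of its teeth on $A$, and records these marks. A sink does the same on $A'$. Whenever a word of $u$, for a mark $x$, precedes a word of $v$, for a mark $y$, the decoder adds $(i+2)\eta$ to the two recorded distances. This is an upper bound on $d(u,v)$. Let $\delta(u,v)$ be the least of all available bounds. The labels are compact by Lemmas~\ref{lem:hierarchy} and~\ref{lem:marks}.

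Let $X_0,\dots,X_t=X$ be the common regions, starting at the root. We may assume that none of the corners and sets $Z(A,A')$ recorded for these regions serves $W$. Then $X$ is not a leaf, and $W$ avoids all these corners. By Lemma~\ref{lem:bridge}, the crossings of $W$ with any one of these frames have a single sign. By (H3), $W$ crosses an arc of $F(X)$. Let $j$ be least such that $W$ crosses an arc $S$ of $F(X_j)$. Every such arc is new.

For $j<\ell\le t$, the path $W$ crosses an arc of $\partial X_\ell$. Otherwise, by (H3), it lies in $X_\ell\cup\partial X_\ell$, and so meets $S$ at an inner vertex of an arc of $\partial X_\ell$. By (H1) and (H2), that arc is a subpath of $S$, so it is crossed after all. A crossing with $\partial X_\ell$ is a crossing with both $F(X_{\ell-1})$ and $F(X_\ell)$. Hence the frames $F(X_j),\dots,F(X_t)$ are all crossed with the same sign. If it is positive, we are done.

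Suppose that it is negative. Let $A$ and $A'$ be the first and last arcs of $F(X_j)$ crossed by $W$. Let $x'$ be the first vertex of $W$ on $A$, and $y'$ its last vertex on $A'$. Then $uWx'$ was a candidate in the definition of the teeth of $u$ on $A$. So $u$ has a mark $x\le x'$ with $d(u,x)\le|uWx'|+4\eta$. Likewise, $v$ has a mark $y\ge y'$ with $d(y,v)\le|y'Wv|+4\eta$. For $i=\lceil|x'Wy'|/\eta\rceil$ we have $x\to y$. Including the two roundings, the resulting bound is at most $|W|+13\eta$.
\end{proof}

\section{Short Labels Exist}\label{sec:upper}

Let $\cA$ be the hierarchy of Section~\ref{sec:twice}. Let $\cB$ be the hierarchy obtained by the same construction with left and right interchanged. Lemma~\ref{lem:oneside} holds for $\cB$ with ``negative'' in place of ``positive''.

A geodesic that is handled by neither hierarchy crosses an arc $A$ from $\cA$ and an arc $B$ from $\cB$ with opposite signs. It is therefore served by a vertex of $Z(A,B)$. However, a terminal has about $\log^2n$ pairs of arcs, and cannot record all these sets. The next two subsections provide substitutes for most of them.

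\subsection{Chords}
Let $Y$ be a region. A \emph{chord} is a geodesic of length at most $\eta$ that has its ends on $\partial Y$ and otherwise lies in $Y$. It divides $D(Y)$ into two closed discs. Let $B$ be a copy of a proper arc on the boundary of $D(Y)$. A chord $C$ is \emph{aligned} with $B$ if one of the two discs, the \emph{near} disc, contains $B$ and lies on the same side of $C$ as of $B$. The other disc is \emph{far}.

\begin{lemma}\label{lem:chord}
There is a small set $Z(Y)$ of vertices with the following property. Every short path in $D(Y)$ that goes from a chord to a boundary arc aligned with it, or from a boundary arc to a chord aligned with it, is served by a vertex of $Z(Y)$.
\end{lemma}
\begin{proof}
Fix $B$. By reversal and reflection, we need only treat paths ending on $B$, with $D=D(Y)$ on the left of $B$. Order the rest of the boundary by continuing in the direction of $B$, from its last vertex to its first. An aligned chord starts at some $s$ and ends at a later $t$, and the boundary interval $[s,t]$ belongs to its far disc.

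This interval contains a corner. Otherwise $s$ and $t$ would be inner vertices of one arc, whose intersection with the chord would be disconnected. For each occurrence $o$ of a corner, consider the aligned chords whose intervals contain $o$. If there are any, choose one, $C^*$, with the earliest start $s^*$, and put $\net(s^*,B)$ into $Z(Y)$.

Let $C$ be any of these chords, starting at $s$. Let $P$ be a short path from $x\in C$ to $y\in B$. Passing to a suffix, we may assume that $P$ lies in the near disc $D'$ of $C$. Since $s$ lies between $s^*$ and $o$, it is in the far disc of $C^*$. So the path $sCxPy$ meets $C^*$, and $d_D(s^*,y)\le2+2\eta$. By Proposition~\ref{pro:disc}, some $z\le y$ in $\net(s^*,B)$ satisfies
\[
\loss_s(z,y)\le\loss_{s^*}(z,y)\le\eta\quad\text{in }D.
\]
A path from $s$ to $B$ can be rerouted along the geodesic $C$ up to its last vertex on $C$. Hence $\loss_s(z,y)$ is the same in $D'$ as in $D$. Applying Proposition~\ref{pro:disc}(ii) in $D'$ gives $\loss_x(z,y)\le\eta$. So $z$ serves $P$.
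\end{proof}

\subsection{Junctions}
Let $X\in\cA$ and $Y\in\cB$. A \emph{junction} of $(X,Y)$ is an end of a nonempty intersection $A\cap B$, where $A$ and $B$ are proper arcs of $F(X)$ and $F(Y)$. A terminal may have about $\log^2n$ junctions, but its distances to them can be compressed.

\begin{lemma}\label{lem:count}
Let $P_1,\dots,P_m$ be pairwise disjoint paths in a plane graph, and let $Q_1,\dots,Q_m$ be pairwise disjoint paths in the same graph, with empty paths allowed. Suppose that each $P_i\cap Q_j$ is empty or a path. Then the set of pairs $(i,j)$ with $P_i\cap Q_j\ne\emptyset$ can be encoded in $\Oh(m\log(2m))$ bits.
\end{lemma}
\begin{proof}
Contract each $Q_j$ to a vertex. The portions of the paths $P_i$ between consecutive paths $Q_j$ become the edges of a loopless plane multigraph $H$. Discard its isolated vertices. Group the edges into \emph{bundles}, putting two edges together whenever they form the whole boundary of a face. Keeping one edge of each bundle leaves no such face. So by Euler's formula there are at most $3m$ bundles, each with at most $m$ edges. Hence $H$, with the cyclic order of edges at each vertex, can be encoded in $\Oh(m\log(2m))$ bits.

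At each vertex, pair the edges that are consecutive portions of the same $P_i$. At most $2m$ edge ends are unpaired, and we list them. The sets $P_i\cap Q_j$ are disjoint and connected, so the pairs at $Q_j$ form a noncrossing matching. We write this matching as a word of brackets.

Paired edges lie in different bundles, because no $P_i$ returns to a path $Q_{j'}$ after leaving it. So every occurrence of ``$(\,)$'' in these words encloses an unpaired end or a gap between two bundles. There are therefore $\Oh(m)$ such occurrences in total, and the words consist of $\Oh(m)$ runs of equal brackets. We store the lengths of the runs.

Finally, for each $P_i$ we store the first $Q_j$ it meets and its first edge in $H$, when these exist. Following the pairings then recovers all paths met by $P_i$.
\end{proof}

\begin{corollary}\label{cor:junction}
Each source $u$ has a compact label with the following property. For all $X\in\cA$ and $Y\in\cB$ containing $u$, it determines which proper arcs of $F(X)$ and $F(Y)$ meet. For each junction $z$ of $(X,Y)$, it gives an upper bound on $d(u,z)$, with error at most $2\eta$ if $d(u,z)\le3$. The same holds for sinks $v$ and distances $d(z,v)$.
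\end{corollary}
\begin{proof}
Take the union of the frames of the regions of $\cA$ containing $u$. Divide its vertices into \emph{parts}: the corners, as one-vertex paths, and the paths left after deleting them. Do the same for $\cB$, but also make each out-portal of $u$ on each proper arc a part by itself. The number $m$ of parts is at most a small multiple of $\log n$. Lemma~\ref{lem:count} encodes which parts meet.

Number the parts consecutively along the interior of each new arc. By (H1), every proper arc then consists of two end parts and an interval of parts, so it takes $\Oh(\log m)$ bits to describe. Store these descriptions and the parts of the portals. Since $\log m$ is small, the label is compact.

For proper arcs $A$ and $B$, the decoder finds the first and last parts of $B$ that meet $A$. This tells it which portals $b$ satisfy $b\le z$ on $B$, for either end $z$ of $A\cap B$. It returns $(i+1)\eta$, where $i$ is the least index of such a portal, or $\infty$ if there is none. Sinks are symmetric.
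\end{proof}

\subsection{Proof of Theorem~\ref{thm:scale}}
Let $X\in\cA$ and $Y\in\cB$ both contain a terminal $t$. We call $(X,Y)$ \emph{special for $t$} if a corner of $F(X)$ lies in a child of $Y$ not containing $t$, or a corner of $F(Y)$ lies in a child of $X$ not containing $t$.

In each hierarchy, the regions that avoid $t$ but whose parents contain $t$ are pairwise disjoint. So each corner of each frame accounts for at most one special pair. The number of special pairs for $t$ is therefore at most a small multiple of $\log n$.

The label of a terminal consists of:
\begin{enumerate}[label=\textup{(\alph*)}]
\item its labels from Lemma~\ref{lem:oneside}, for both hierarchies;
\item its label from Corollary~\ref{cor:junction};
\item a record of $Z(Y')$, for each child $Y'$ of each region containing it in either hierarchy; and
\item a record of $Z(A,B)$, for each of its special pairs $(X,Y)$ and all proper arcs $A$ of $F(X)$ and $B$ of $F(Y)$.
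\end{enumerate}
Regions containing the terminal are named by their depths, and children and arcs by their numbers. So the label is compact, and the decoder can match entries that concern common regions. It returns the least of the bounds from (a) and the sums of matching entries from (b)--(d). Each of these is at least $d(u,v)$.

Let $W$ be a short geodesic from a source $u$ to a sink $v$, and suppose that the answer exceeds $|W|+13\eta$. Let $X\in\cA$ and $Y\in\cB$ be the lowest common regions. By Lemma~\ref{lem:oneside}, neither is a leaf, and $W$ avoids the corners of both frames. Moreover, $W$ crosses arcs of $F(X)$ only positively and arcs of $F(Y)$ only negatively. Let $X_u$ and $Y_u$ be the children containing $u$. By (b) and (c), $W$ is served by no junction of $(X,Y)$, and by no vertex of $Z(Y')$ for a child $Y'$ of $X$ or $Y$.

\begin{claim}
The pair $(X,Y)$ is special for $v$.
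\end{claim}
\begin{proof}
Let $A$ be the first arc of $\partial X_u$ crossed by $W$, and let $B$ be the first arc of $\partial Y_u$ crossed by $W$. Both exist by (H3).

The path $W\cap A$ is disjoint from $F(Y)$. Indeed, suppose that it meets an arc $B'$ of $F(Y)$. Then $B'$ is proper, and $W$ meets $A\cap B'$ and avoids its ends. By Proposition~\ref{pro:cross}(ii), $W$ crosses $B'$ positively, which is false. Likewise, $W\cap B$ is disjoint from $F(X)$. By the mirror symmetry between the hierarchies, we may assume that $W\cap A$ comes before $W\cap B$ on $W$.

Let $y$ be the first vertex of $W$ on $B$. By (H3), $uWy$ lifts to $D(Y_u)$. It ends on a copy of $B$ that has the disc on its left, and $W\cap A$ lies in the open region $Y_u$. If an end of $A$ lies in $Y_u$, the claim holds, since $v\notin Y_u$.

Otherwise, extend $W\cap A$ along $A$ in both directions to a chord $C$. Fix $x\in W\cap C$. The path $W$ crosses $C$ positively and does not meet it again, so $y$ lies in the disc on the left of $C$. Since $A\cap B$ is connected, at most one end of $C$ is on $B$.

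\smallskip\noindent\textit{Case 1.} $C$ ends at an inner vertex $z$ of our copy of $B$. Then $z$ is a junction, and $z\le y$ on $B$. The path $xCzBy$ has length at most $2\eta$, so $z$ serves $W$.

\smallskip\noindent\textit{Case 2.} $C$ starts at an inner vertex $z$ of this copy. Then $y\le z$ on $B$, and $zCxWyBz$ is a nontrivial closed directed walk.

\smallskip\noindent\textit{Case 3.} No end of $C$ is an inner vertex of this copy. Then the whole copy lies in the disc on the left of $C$, so $C$ is aligned with it. By Lemma~\ref{lem:chord}, a vertex of $Z(Y_u)$ serves $xWy$, and hence $W$.

\smallskip
Each case is impossible, and the claim follows.
\end{proof}

Reversing all edges preserves the signs of crossings, the junctions, and the property of the sets $Z(Y')$. So the same argument, applied at the other end of $W$, shows that $(X,Y)$ is special for $u$. Thus both terminals record $Z(A,B)$, where $A$ and $B$ are the arcs in the proof of the claim. The path $W$ crosses them with opposite signs, so by Lemma~\ref{lem:bridge} a vertex of this set serves $W$. The answer is then at most $|W|+4\eta$, a contradiction.

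Together with the initial perturbation, the error is at most $14\eta=\epsilon$. This proves Theorem~\ref{thm:scale}, and with it Theorem~\ref{thm:upper}.\qed

\section{Both Logarithms Are Necessary}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. Set $\gamma=\lceil4\alpha\rceil$ and $\Gamma=\gamma^2$. For a positive integer $k$ and a matrix $\beta\in\{1,\gamma\}^{k\times k}$, we define a \emph{gadget}. Its vertices are the pairs $(i,j)$ with $0\le i,j\le k$ and one more vertex $t$. We write $s=(0,0)$. Its edges are:
\begin{enumerate}
\item $(i,j-1)\to(i,j)$, of length $0$, for $0\le i\le k$ and $1\le j\le k$;
\item $(i-1,0)\to(i,0)$, of length $0$, for $1\le i\le k$;
\item $(i,j)\to(i-1,j)$, of length $\beta_{ij}\Gamma^{k+i-j}$, for $1\le i,j\le k$; and
\item $(k,0)\to t$ and $(0,k)\to t$, of length $0$.
\end{enumerate}
The gadget is acyclic and planar, with $s$ and $t$ on the outer face. Every vertex lies on a path from $s$ to $t$, and $d(s,t)=0$. Its $2k$ \emph{slots} are the edges entering $(1,0),\dots,(k,0)$ and the edges leaving $(0,1),\dots,(0,k)$.

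\begin{proposition}\label{pro:gadget}
For $1\le i,j\le k$,
\[
\beta_{ij}\Gamma^{k+i-j}\le d\bigl((i,0),(0,j)\bigr)\le(\beta_{ij}+1)\Gamma^{k+i-j}.
\]
Hence an approximation of this distance with stretch $\alpha$ determines $\beta_{ij}$.
\end{proposition}
\begin{proof}
Every such path uses an edge $(i,j')\to(i-1,j')$ with $1\le j'\le j$. Since $\Gamma\ge\gamma$, the cheapest of these has $j'=j$. For the upper bound, follow row $i$ to column $j$ and then go down. The edges below row $i-1$, together with the one leaving it, have total length at most $\Gamma^{k+i-j}\gamma/(\Gamma-1)\le\Gamma^{k+i-j}$. The last statement holds because $2\alpha<\gamma$.
\end{proof}

Let $H_0$ be a directed path from $s$ to $t$ with two edges of length zero, and call its middle vertex a \emph{probe}. To construct $H_h$, take a gadget with a uniformly random matrix, and replace each slot by an independent copy of $H_{h-1}$. Then $H_h$ is acyclic and planar, has $\Oh((2k)^{h+1})$ vertices, and has lengths at most $\Gamma^{2k}$. Its probes have natural addresses in $\{1,\dots,2k\}^h$.

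A substituted copy can be entered only at its $s$ and left only at its $t$. So, in any gadget of $H_h$, the distance from a probe in the slot entering $(i,0)$ to a probe in the slot leaving $(0,j)$ is the distance in Proposition~\ref{pro:gadget}. Therefore the labels of one probe from each slot of a gadget determine its matrix.

\begin{lemma}\label{lem:entropy}
Every scheme of stretch $\alpha$ for the digraphs $H_h$ uses a label of at least $hk/2-1$ bits.
\end{lemma}
\begin{proof}
We write $\mathsf H$ for entropy. For $0\le\ell\le h$, let $\Theta_\ell$ be the list of matrices of the gadgets at depths less than $\ell$. For a word $\sigma$ of length $h-\ell$, let $\Lambda_\sigma$ be the list of labels of the $(2k)^\ell$ probes whose addresses end with $\sigma$. Then $\Lambda_\sigma$ determines $\Theta_\ell$. Let $e_\ell$ be the average of $(2k)^{-\ell}\,\mathsf H(\Lambda_\sigma\mid\Theta_\ell)$ over these words $\sigma$.

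Now let $\sigma$ have length $h-\ell-1$. The list $\Lambda_\sigma$ is the union of the lists $\Lambda_{a\sigma}$ for $1\le a\le2k$. It determines the $(2k)^\ell$ matrices at depth $\ell$, which are independent of $\Theta_\ell$. Hence
\[
(2k)^\ell k^2+\mathsf H(\Lambda_\sigma\mid\Theta_{\ell+1})
=\mathsf H(\Lambda_\sigma\mid\Theta_\ell)
\le\sum_{a=1}^{2k}\mathsf H(\Lambda_{a\sigma}\mid\Theta_\ell).
\]
Averaging and dividing by $(2k)^{\ell+1}$ gives $e_\ell\ge e_{\ell+1}+k/2$. So $e_0$, the average entropy of a single label, is at least $hk/2$. A random string of at most $L$ bits has entropy at most $L+1$.
\end{proof}

Take $k=\lfloor\log N/(2\log\Gamma)\rfloor$, and let $h$ be largest such that $H_h$ has at most $n$ vertices. Since $k\le n^{1/4}$, we have $h=\Omega(\log n/\log k)$. Lemma~\ref{lem:entropy} gives the first statement of Theorem~\ref{thm:lower}.

For the second, use this construction with both parameters $n$ and $N$ replaced by an integer $n_0$. Replace every edge of length $\ell$ by a directed path with $n_0\ell+2$ edges of length $1$. The result has $\Oh(n_0^3)$ vertices, so we may take $n_0=\Theta(n^{1/3})$. As every edge has been subdivided, the result is the directed cover graph of a poset, with zero $s$ and one $t$.

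An old distance $d$ becomes a number between $n_0d$ and $n_0(d+2)$. The distance in Proposition~\ref{pro:gadget} is now at most $3n_0\Gamma^{k+i-j}$ when $\beta_{ij}=1$, and at least $\gamma n_0\Gamma^{k+i-j}$ otherwise. Since $3\alpha<\gamma$, the labels still determine the matrices, and the proof of Lemma~\ref{lem:entropy} applies unchanged. This gives the bound $\Omega(\log^2n/\log\log n)$ and completes the proof of Theorem~\ref{thm:lower}.\qed

\section{Acknowledgments and AI usage}

Several ingredients come from earlier work. The layering, the use of short directed separators, and portals are due to Thorup~\cite{Tho04}. Proposition~\ref{pro:disc}(ii) is the standard Monge inequality for planar distances. The phenomenon behind Lemma~\ref{lem:bridge}, for paths that leave and rejoin a directed path on one side, is exploited by Boneh, Chechik, Golan, Mozes and Weimann~\cite{BCGMW25}. Working with two mirror-image structures follows the leftmost and rightmost trees of~\cite{BMT22}. The multiplicative reweighting is in the style of Welzl~\cite{Wel88}. Lemma~\ref{lem:count} adapts normal coordinates for disjoint curves; see Fox, Pach and Suk~\cite{FPS24} for related enumeration results. Section~\ref{sec:lower} combines grid gadgets with an entropy form of the recursive argument for trees, both going back to Gavoille, Peleg, P\'erennes and Raz~\cite{GPPR04}.

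This paper was written by an AI model, and its proofs have not been independently refereed.

\begin{thebibliography}{99}

\bibitem{BMT22} H.~S. Blake, P.~Micek and W.~T. Trotter. Boolean dimension and dim-boundedness: Planar cover graph with a zero. arXiv:2206.06942.

\bibitem{BCGMW25} I.~Boneh, S.~Chechik, S.~Golan, S.~Mozes and O.~Weimann. \~Optimal fault-tolerant labeling for reachability and approximate distances in directed planar graphs. \emph{STOC 2025}, 2249--2256. arXiv:2503.18474.

\bibitem{CCLMST23} H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon and C.~Than. Covering planar metrics (and beyond): $O(1)$ trees suffice. \emph{FOCS 2023}. arXiv:2306.06215.

\bibitem{FPS24} J.~Fox, J.~Pach and A.~Suk. Enumeration of intersection graphs of $x$-monotone curves. arXiv:2405.20547.

\bibitem{GPPR04} C.~Gavoille, D.~Peleg, S.~P\'erennes and R.~Raz. Distance labeling in graphs. \emph{J. Algorithms} 53 (2004), 85--112.

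\bibitem{GM59} E.~N. Gilbert and E.~F. Moore. Variable-length binary encodings. \emph{Bell System Tech. J.} 38 (1959), 933--967.

\bibitem{HRT15} J.~Holm, E.~Rotenberg and M.~Thorup. Planar reachability in linear space and constant time. \emph{FOCS 2015}, 370--389.

\bibitem{LW21} H.~Le and C.~Wulff-Nilsen. Optimal approximate distance oracle for planar graphs. \emph{FOCS 2021}. arXiv:2111.03560.

\bibitem{NP89} J.~Ne\v{s}et\v{r}il and P.~Pudl\'ak. A note on Boolean dimension of posets. In \emph{Irregularities of Partitions}, Springer, 1989, 137--140.

\bibitem{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM} 51 (2004), 993--1024.

\bibitem{Wel88} E.~Welzl. Partition trees for triangle counting and other range searching problems. \emph{SoCG 1988}, 23--33.

\end{thebibliography}
\end{document}
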